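\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}

\title{Gradient estimates for kinetic Fokker-Planck equations with $p$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded weak solutions of the kinetic $p$-Laplace equation have a H\"older continuous velocity gradient for every $1<p<\infty$. The result holds for general monotone vector fields that are measurable in time, H\"older continuous in velocity and, in the model cases, merely continuous in position. Boundedness is automatic for $2-\frac2{n+1}<p<2+\frac2n$ and cannot be dropped outside the closure of this interval. We also bound the gradient pointwise by the kinetic Riesz potential of the data and an $L^1$-type norm of the solution, and show that such a bound holds if and only if $2-\frac2{2n+1}<p<2+\frac1n$. This extends results of Kim, Lee and Nowak for $p=2$.
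\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear kinetic equations with $p$-growth}
This paper concerns the velocity gradient of weak solutions $f=f(t,x,v)$ of
\begin{equation}\label{eq.main}
\partial_tf+v\cdot\nabla_xf-\dv_v(a(t,x,v,\nabla_vf))=\mu\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R\times\R^n\times\R^n$ is open and $n\ge1$. The model is the kinetic $p$-Laplace equation
\begin{equation}\label{eq.model}
\partial_tf+v\cdot\nabla_xf=\dv_v(|\nabla_vf|^{p-2}\nabla_vf).
\end{equation}
The following assumption is in force throughout.

\begin{assumption}\label{assump}
The field $a(z,\xi)$ is measurable in $z=(t,x,v)$ and $a(z,0)=0$. There are $p\in(1,\infty)$, $s\ge0$ and $\Lambda\ge1$ such that for all $\xi\ne\xi'$, with $\Sigma=s+|\xi|+|\xi'|$,
\[
|a(z,\xi)-a(z,\xi')|\le\Lambda\Sigma^{p-2}|\xi-\xi'|,\qquad
(a(z,\xi)-a(z,\xi'))\cdot(\xi-\xi')\ge\Lambda^{-1}\Sigma^{p-2}|\xi-\xi'|^2.
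\]
\end{assumption}

For $p=2$, Kim, Lee and Nowak \cite{KLN} proved that $\nabla_vf$ is H\"older continuous if the coefficients are, and that it obeys a pointwise Riesz potential estimate if they are Dini continuous. For $p\ne2$, Dietert, Niebel and Zacher \cite{DNZ} proved local boundedness for $p$ near $2$ and left the H\"older continuity of $f$ open. We extend both results of \cite{KLN} to $p\neq2$ and determine for which $p$ they hold.

\subsection{Schauder-type velocity gradient regularity}
The terms in the next two theorems are defined in Section \ref{setup}. An \emph{affine function} always means a function $\ell=k+q\cdot v$ of the velocity alone.

\begin{theorem}[Gradient regularity for all $p$]\label{thm.hol}
Let $1<p<\infty$ and $4n+2<m<\infty$. There is $\alpha=\alpha(n,p,\Lambda,m)\in(0,1)$ with the following property. If $a$ is H\"older continuous with exponent $\beta\in(0,\alpha)$ and $\mu\in L^m_{\rm loc}(\Omega)$, then every locally bounded weak solution of \eqref{eq.main} satisfies $\nabla_vf\in C^\beta_{\rm kin}(\Omega)$. Moreover, for $z_0$ in a compact subset of $\Omega$ and all small $R$,
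\begin{equation}\label{camp}
\inf_{\ell\text{ affine}}\|f-\ell\|_{L^\infty(Q_R(z_0))}\le cR^{1+\beta},
\end{equation}
where $c$ depends on $f$ only through a local bound for $|f|$.
\end{theorem}

Boundedness cannot be omitted from this statement. Apart from two endpoints, we can say exactly when it is automatic.

\begin{theorem}[The boundedness hypothesis]\label{thm.bdd}
\leavevmode
\begin{enumerate}
\item[(a)] If $2-\frac2{n+1}<p<2+\frac2n$ and $\mu=0$, then every weak solution of \eqref{eq.main} is locally bounded. No continuity of $a$ in $z$ is needed.
\item[(b)] If $1<p<2-\frac2{n+1}$ or $p>2+\frac2n$, then \eqref{eq.model} has a weak solution near the origin such that $f$ and $\nabla_vf$ are unbounded in every neighbourhood of the origin.
\end{enumerate}
\end{theorem}

We do not settle the endpoints $p=2-\frac2{n+1}$ and $p=2+\frac2n$. For $p=2$ and $\mu=0$, Theorems \ref{thm.hol} and \ref{thm.bdd} give the nonlinear Schauder-type theorem of \cite[Section 1.2]{KLN}, under a weaker assumption in $x$ (Remark \ref{rmk.x}).

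\subsection{Setting}\label{setup}
Write $z_0\circ z=(t_0+t,x_0+x+tv_0,v_0+v)$. For $r,\tau,\lambda>0$ we use the cylinders
\[
Q_{r,\tau}(z_0)=z_0\circ\big((-\tau,0]\times B_{r\tau}\times B_r\big),\qquad Q_r=Q_{r,r^2},\qquad Q_r^\lambda=Q_{r,\lambda^{2-p}r^2},
\]
and we omit the centre if it is the origin. If $Q(t)$ denotes the time slice of a cylinder $Q$, we put
\[
\|g\|_{*,Q}=\esssup_t\fint_{Q(t)}|g|\,dx\,dv,\qquad E(g;Q)=\inf_{k\in\R}\|g-k\|_{*,Q}.
\]
The space $C^\beta_{\rm kin}(\Omega)$ consists of the locally bounded $g$ with $|g(z)-g(z_0)|\le cR^\beta$ for $z\in Q_R(z_0)$, locally uniformly in $z_0$ and for small $R$.

\begin{definition}[Weak solutions]
Let $\mu\in L^1_{\rm loc}(\Omega)$. A weak solution of \eqref{eq.main} is a function $f\in L^{\max\{2,p\}}_{\rm loc}(\Omega)$ with $\nabla_vf\in L^p_{\rm loc}(\Omega)$ that satisfies \eqref{eq.main} in the sense of distributions.
\end{definition}

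\begin{definition}[Dini and H\"older coefficients]\label{def.coef}
Let $\omega,\omega_0$ be nondecreasing functions with $\omega(0+)=\omega_0(0+)=0$. We say that $a$ has moduli $(\omega,\omega_0)$ if
\begin{align}
|a(t,x,v,\xi)-a(t,x,v',\xi)|&\le\omega(|v-v'|)(s+|\xi|)^{p-1},\label{mod.v}\\
|D(\xi)-D(\xi')|&\le\omega(|x-y|^{\frac13})\Sigma^{p-1}+\omega_0(|x-y|^{\frac13})\Sigma^{p-2}|\xi-\xi'|,\label{mod.x}
\end{align}
where $D(\xi)=a(t,x,v,\xi)-a(t,y,v,\xi)$. We call $a$ \emph{Dini continuous} if $\int_0^1\omega(r)\frac{dr}r<\infty$, and \emph{H\"older continuous with exponent $\beta$} if $\omega(r)\le cr^\beta$. No rate is imposed on $\omega_0$, and no regularity in $t$.
\end{definition}

\begin{remark}[Dependence on the position]\label{rmk.x}
The conditions in \cite{KLN} correspond to $p=2$, $s=0$ and $\omega_0=0$. If $a=A(z)\xi$ with a matrix $A$, or $a=A(z)|\xi|^{p-2}\xi$ with a scalar $A$, the last term in \eqref{mod.x} absorbs the whole dependence on $x$. Then $A$ has to be H\"older or Dini continuous only in $v$, and uniform continuity in $x$ suffices.
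\end{remark}

Finally, $|\mu|(Q)=\|\mu\|_{L^1(Q)}$, and the kinetic Riesz potential is
\[
I_1^{|\mu|}(z_0,R)=\int_0^R\frac{|\mu|(Q_r(z_0))}{r^{4n+1}}\frac{dr}r.
\]

\subsection{Fine gradient regularity}
The natural range for potential estimates turns out to be
\begin{equation}\label{range}
2-\frac2{2n+1}<p<2+\frac1n.
\end{equation}

\begin{theorem}[Intrinsic gradient potential estimates]\label{thm.pot}
Assume \eqref{range}, let $a$ be Dini continuous, and let $f$ be a weak solution of \eqref{eq.main}. There is $c=c(n,p,\Lambda,\omega,\omega_0)$ such that the following holds for almost every $z_0\in\Omega$. If $Q_R^\lambda(z_0)\Subset\Omega$, $R\max\{1,\lambda^{(2-p)/3}\}\le1$ and
\begin{equation}\label{pot}
\lambda\ge c\left(s+\frac{E(f;Q^\lambda_R(z_0))}R+\lambda^{n(p-2)}\int_0^R\frac{|\mu|(Q^\lambda_r(z_0))}{r^{4n+1}}\frac{dr}r\right),
\end{equation}
then $|\nabla_vf(z_0)|\le\lambda$.
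\end{theorem}

\begin{corollary}[Estimates on standard cylinders]\label{cor.pot}
In the setting of Theorem \ref{thm.pot}, let $\vartheta=1-\max\{n(p-2),(n+\frac12)(2-p)\}>0$. For almost every $z_0$ and every $R\le1$ with $Q_R(z_0)\Subset\Omega$,
\[
|\nabla_vf(z_0)|\le c\left(1+s+\frac{E(f;Q_R(z_0))}R+I_1^{|\mu|}(z_0,R)\right)^{1/\vartheta}.
\]
\end{corollary}

\begin{remark}[The case $p=2$]
For $p=2$ and $s=0$, apply Theorem \ref{thm.pot} on $Q_{R/8}(z_0)$ and Lemma \ref{lem.poinc}(b) on $Q_{R/2}(z_0)$. For $R\le1$ this gives the estimate of \cite[Section 1.4]{KLN},
\[
|\nabla_vf(z_0)|\le c\fint_{Q_R(z_0)}|\nabla_vf|\,dz+c\,I_1^{|\mu|}(z_0,R),
\]
now without a Dini condition in $x$ in the situation of Remark \ref{rmk.x}.
\end{remark}

Outside \eqref{range}, endpoints included, no estimate like that of Corollary \ref{cor.pot} is possible.

\begin{theorem}[Sharpness of the range]\label{thm.sharp}
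If $p>1$ violates \eqref{range}, there are bounded weak solutions $f_j$ of \eqref{eq.model} in $Q_1$ with $\sup_j\|f_j\|_{*,Q_1}<\infty$ and $\|\nabla_vf_j\|_{L^\infty(Q_{1/2})}\to\infty$.
\end{theorem}

\subsection{Related previous results}
For $p=2$ and measurable coefficients, boundedness and H\"older continuity of solutions are known, see \cite{PP,GIMV} for linear and \cite{GN} for nonlinear equations. Integral gradient estimates for linear equations with VMO coefficients are in \cite{DY}. The work closest to ours is \cite{KLN}. It also treats data in divergence form, and all exponents $\beta<1$ for linear equations, which we do not. At the level of second derivatives, regularity of the coefficients and data in $v$ alone does not give Schauder estimates \cite{DW}.

For $p\ne2$, the paper \cite{DNZ} introduces intrinsic kinetic cylinders. It proves local boundedness of subsolutions, for fields that need not be monotone, when $2-\frac2{3n+2}<p<2+\frac2n$. Theorem \ref{thm.bdd} lowers the left endpoint for solutions of monotone equations and shows that the right endpoint cannot be raised. We know of no earlier continuity theorem for \eqref{eq.model} with $p\ne2$, for $f$ or for $\nabla_vf$. H\"older continuity of $f$ for merely measurable coefficients is not settled here.

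For parabolic equations, gradient H\"older regularity goes back to DiBenedetto and Friedman \cite{DF}, see also \cite{DiB}. Gradient potential estimates are due to Duzaar and Mingione \cite{DM} for $p=2$ and to Kuusi and Mingione \cite{KM} in intrinsic form, see also \cite{DZ}. The upper restrictions on $p$ in Theorems \ref{thm.bdd} and \ref{thm.sharp} come from concentration in $(t,x)$ at a fixed velocity scale.

\subsection{Technical approach and novelties}
The proof in \cite{KLN} iterates the kinetic H\"older estimate on difference quotients. For $p\ne2$ these solve degenerate equations, for which no such estimate is available. We use Galilean invariance in its place. If $w$ solves an equation with $a=a(t,\xi)$, then so does $w(t,x+(t-t_0)h,v+h)$. At time $t_0$ the difference of the two solutions is an increment in $v$. After a time $\tau$ it also contains the increment $\tau h$ in $x$. Monotonicity alone then shows that a solution which is Lipschitz in $v$ is almost $C^{1/2}$ in $x$. This is better than the exponent $1/3$ given by kinetic scaling, so at small scales $w$ is close to a solution of the \emph{parabolic} equation and inherits its regularity. A scaling argument then bounds the Lipschitz constant. The kinetic H\"older theory is not used.

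Several other ideas are borrowed. The parabolic step is the alternative of \cite{DF}. Coefficients and data are handled by Caffarelli's improvement of flatness \cite{Caf}, with estimates that are uniform under shifts of the gradient as in \cite{IS13}. The gain of integrability through Kolmogorov's fundamental solution comes from \cite{PP}. The form of Theorem \ref{thm.pot} and the exit time argument in its proof follow \cite{KM}.

\subsection{Outline}
Section \ref{sec2} collects basic tools. Section \ref{sec3} treats constant coefficients, and Section \ref{sec4} contains the sup bounds and comparison estimates. The positive results are proved in Section \ref{sec5} and the counterexamples are built in Section \ref{sec6}. Appendix \ref{appen} solves the boundary value problem that we use.

\section{Preliminaries}\label{sec2}
We write $\T=\partial_t+v\cdot\nabla_x$, $\nabla=\nabla_v$, $\dv=\dv_v$, $N=4n+2$ and $\bar p=\min\{p,p'\}$. We fix $m>N$, taking $m=N+1$ where no $m$ is given. Constants $c$ depend on $n,p,m$, on the ellipticity constant and on the parameters named in each statement.

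\subsection{Normalized vector fields}
A \emph{gauge} is a continuous function $\varphi$ on $[0,\infty)$, positive on $(0,\infty)$, with $\varphi(1)=1$ and
\[
\min\{y,y^{p-1}\}\le\varphi(\lambda y)/\varphi(\lambda)\le\max\{y,y^{p-1}\}\qquad(\lambda,y>0).
\]
Gauges are increasing. A field $b(z,\xi)$ has \emph{$(\varphi,K)$-growth} if
\[
|b(z,\xi)|\le K(1+\varphi(|\xi|)),\qquad b(z,\xi)\cdot\xi\ge K^{-1}\varphi(|\xi|)|\xi|-K.
\]
For $y\ge1$ we have $y^{\bar p}+\varphi(y)^{\bar p}\le2y\varphi(y)$. So such a field satisfies
\begin{equation}\label{coerc}
b(z,\xi)\cdot\xi\ge c^{-1}\big(|\xi|^{\bar p}+|b(z,\xi)|^{\bar p}\big)-c,\qquad c=c(p,K).
\end{equation}
We call a Carath\'eodory field $b$ \emph{admissible} if it is monotone in $\xi$, has $(y^{p-1},K)$-growth for some $K$, and there is $\xi_*\in\R^n$ such that $b(z,\xi_*)$ does not depend on $v$. Admissibility is only used qualitatively.

For $L\ge1$, let $\B=\B(L)$ be the class of fields $b(t,\xi)$, measurable in $t$ and $C^1$ in $\xi$, such that $b(t,0)=0$ and, for some $s_b>0$ and $q_b\in\R^n$,
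\[
|\nabla_\xi b|\le L\varpi(\xi),\qquad\nabla_\xi b\,\zeta\cdot\zeta\ge L^{-1}\varpi(\xi)|\zeta|^2,\qquad
\varpi(\xi)=\Big(\frac{s_b+|q_b+\xi|}{s_b+|q_b|+1}\Big)^{p-2}.
\]
All estimates will be independent of $s_b$ and $q_b$. These fields are admissible, with $\xi_*=0$. The gauge of $b\in\B$ is
\[
\varphi(y)=\Big(\frac{s_b+|q_b|+y}{s_b+|q_b|+1}\Big)^{p-2}y.
\]
Integrating $\nabla_\xi b$ along segments gives
\begin{equation}\label{Bprop}
\begin{gathered}
|b(t,\xi)|\le c\varphi(|\xi|),\qquad b(t,\xi)\cdot\xi\ge c^{-1}\varphi(|\xi|)|\xi|,\\
|b(t,\xi)-b(t,\xi')|\le c|\xi-\xi'|^{\min\{1,p-1\}}\quad\text{for }|\xi|,|\xi'|\le1.
\end{gathered}
\end{equation}
A field $b$ is \emph{$\delta$-close} to $b_0\in\B$ if $|b(z,\xi)-b_0(t,\xi)|\le\delta(1+\varphi(|\xi|))$, where $\varphi$ is the gauge of $b_0$. For small $\delta$ it then has $(\varphi,c)$-growth. The next lemma is a direct computation.

\begin{lemma}[Scaling]\label{lem.scale}
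Let $\varphi$ be a gauge, $r,\lambda>0$, $\tau=r^2\lambda/\varphi(\lambda)$ and $\bar z=z_0\circ(\tau t,r\tau x,rv)$. If $\T w=\dv b(z,\nabla w)$ in $Q_{r,\tau}(z_0)$, then $\tilde w(z)=w(\bar z)/(r\lambda)$ solves the same equation in $Q_1$ with the field $\tilde b(z,\xi)=b(\bar z,\lambda\xi)/\varphi(\lambda)$.

If $b\in\B$ has gauge $\varphi$, then $\tilde b\in\B$ with parameters $s_b/\lambda$ and $q_b/\lambda$. If $b$ has $(\varphi,K)$-growth and $\lambda\ge1$, then $\tilde b$ has $(\varphi(\lambda\,\cdot)/\varphi(\lambda),K)$-growth.
\end{lemma}

We will use the weight $d(z)=\min\{1+t,1-|x|,1-|v|\}$ on $Q_1$. Note that
\begin{equation}\label{incl}
Q_{r,\tau}(z_0)\subset\{d\ge d(z_0)/2\}\qquad\text{if }r,\tau\le d(z_0)/8.
\end{equation}

\subsection{Energy identities and boundary value problems}
The translations $z\mapsto z'\circ z$ commute with $\T$ and $\nabla$. Hence so does the mollification
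\[
u_\eps(z)=\int u(z'\circ z)\psi_\eps(z')\,dz',
\]
where $\psi_\eps$ is a mollifier supported in $\{|z'|<\eps,\ t'<0\}$. It follows that if $\T u=\dv F+g$ with $\nabla u\in L^p$, $F\in L^{p'}$ and $g\in L^1$, then
\begin{equation}\label{chain}
\T\Psi(u)=\dv(\Psi'(u)F)-\Psi''(u)F\cdot\nabla u+\Psi'(u)g
\end{equation}
whenever $\Psi'$ is bounded, Lipschitz and piecewise $C^1$. Boundedness of $\Psi'$ is not needed if $u$ is bounded, or if $g=0$ and $u\in L^{\max\{2,p\}}$.

Let $\mathbb T=\R^n/4\mathbb Z^n$ and $\mathcal D=(t_1,t_2)\times\mathbb T\times B_r$, with parabolic boundary $\partial_*\mathcal D=\{t=t_1\}\cup\{|v|=r\}$. Let $\chi(t,x)\ge0$ be Lipschitz with $\partial_t\chi+r|\nabla_x\chi|\le0$, so that $\T\chi\le0$ in $\mathcal D$. Suppose that $\T u=\dv F+g$ near $\operatorname{supp}\chi$ with $g$ bounded, that $\Psi\ge0$ is convex, and that $\Psi(u)$ and $\Psi'(u)$ vanish on $\partial_*\mathcal D$ near $\operatorname{supp}\chi$. Then
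\begin{equation}\label{energy}
\int_{\{t\}}\Psi(u)\chi+\int_{t_1}^t\!\!\int\chi\Psi''(u)F\cdot\nabla u\le\int_{t_1}^t\!\!\int\chi\Psi'(u)g.
\end{equation}
To see this one mollifies in $x$ only, which preserves the boundary condition, and uses the usual parabolic chain rule. For monotone fields, $\Psi(u)=u_+^2$ gives the \emph{comparison principle}: a subsolution that lies below a supersolution on $\partial_*\mathcal D$ near $\operatorname{supp}\chi$ lies below it in $\{\chi>0\}$. Besides $\chi=1$ we use, for $t\in(-r^2,0]$ and $r\le\frac12$,
\[
\chi_r=\min\{1,(2-r^{-3}(|x|+rt))_+\},
\]
which equals $1$ on $Q_r$ and vanishes for $|x|\ge3r^3$. The following lemma is proved in Appendix \ref{appen}.

\begin{lemma}\label{lem.exist}
Let $b$ be admissible and $\phi$ Lipschitz on $\overline{\mathcal D}$. Then $\T w=\dv b(z,\nabla w)$ has a unique solution in $\mathcal D$ with $w=\phi$ on $\partial_*\mathcal D$, in the sense that
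\[
w-\phi\in C([t_1,t_2];L^2)\cap L^p((t_1,t_2)\times\mathbb T;W_0^{1,p}(B_r)),\qquad (w-\phi)(t_1)=0.
\]
It is bounded, and $\inf\phi\le w\le\sup\phi$ if $\xi_*=0$. If $b\in\B$ and $\phi$ is smooth, then $\nabla w\in L^\infty(\mathcal D)$.
\end{lemma}

\subsection{Poincar\'e-type inequalities}
Let $\Gamma(z,z')$ be Kolmogorov's fundamental solution of $\T-\Delta_v$ \cite{Kol}. It vanishes for $t\le t'$ and is smooth off the diagonal. By its explicit Gaussian form, for $j=0,1$ the $L^\sigma$ norm of $\nabla_{v'}^j\Gamma$, in $(x,v)$ or in $(x',v')$, equals $c(t-t')^{-j/2-2n(1-1/\sigma)}$. Hence for $H,g$ supported in $Q_1$, the function $y=\Gamma*(\dv H+g)$ satisfies
\begin{equation}\label{gamma}
\|y\|_{L^\sigma(Q_1)}\le c_\sigma(\|H\|_{1}+\|g\|_{1})\quad\Big(1\le\sigma<\frac N{N-1}\Big),\qquad \|y\|_{L^\infty(Q_1)}\le c\|H\|_\infty\quad\text{if }g=0.
\end{equation}

\begin{lemma}\label{lem.poinc}
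Let $\T u=\dv F+\mu$ in $Q_1$, with $\nabla u\in L^p$, $F\in L^{p'}$ and $\mu\in L^1$.
\begin{enumerate}
\item[(a)] If $\mu=0$, then $\osc_{Q_{1/2}}u\le c(\|\nabla u\|_\infty+\|F\|_\infty)$.
\item[(b)] If $F\cdot\nabla u\ge0$, then $E(u;Q_{1/4})\le cM$, where $M=\|\nabla u\|_1+\|F\|_1+\|\mu\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1=\Gamma*(\dv(1_{Q_1}(F-\nabla u))+1_{Q_1}\mu)$ and $u_2=u-u_1$. Then $u_2$ solves Kolmogorov's equation in $Q_1$, and so do
\[
\nabla_xu_2=-(\T-\Delta_v)\nabla u_2\qquad\text{and}\qquad\nabla u_2+t\nabla_xu_2.
\]
Since $\nabla u_2=\nabla u-\nabla u_1$ and $\|u_1\|_{L^1(Q_1)}\le cM$, both functions are bounded by $cM$ in $W^{-3,1}(Q_1)$. Represent them by $\Gamma$ after multiplication with a cutoff. As $\Gamma$ is smooth off the diagonal, they are bounded by $cM$ in $C^1(Q_{1/2})$. This bounds $\nabla_xu_2$, $\nabla u_2$ and $\partial_tu_2=\Delta_vu_2-v\cdot\nabla_xu_2$, so $\osc_{Q_{1/2}}u_2\le cM$.

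Now (a) follows from \eqref{gamma}, and so does $\|u-k\|_{L^1(Q_{1/2})}\le cM$ for some $k$. For (b), integrate \eqref{chain} against a cutoff, with convex functions $\Psi$ that approximate $|\cdot-k|$.
\end{proof}

\section{Gradient H\"older regularity for homogeneous equations with constant coefficients}\label{sec3}
In this section a \emph{solution} is a weak solution of $\T w=\dv b(t,\nabla w)$ in $Q_1$ with $b\in\B$ and $\nabla w\in L^\infty(Q_1)$. By Lemma \ref{lem.poinc}(a), solutions are continuous, and
\begin{equation}\label{osc}
|\nabla w|\le1\quad\Longrightarrow\quad\osc_{Q_r}w\le cr\quad\text{for }r\le\tfrac12.
\end{equation}
We say that $w$ has an \emph{expansion of order $\alpha$} with constant $c$ if there is an affine $\ell$ with
\[
|\nabla\ell|\le c,\qquad|w-\ell|\le cr^{1+\alpha}\ \text{ in }Q_r\quad\text{for all }r\le\tfrac12.
\]
Given a bound for $\osc_{Q_{1/2}}w$, it is enough to check the second inequality for small $r$, with $\ell$ depending on $r$. Indeed, the functions $\ell$ at dyadic radii then converge geometrically.

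We begin with the parabolic case, following \cite{DF}. We include the proof because we need uniformity in $\B$. Let $P_r=(-r^2,0]\times B_r$. We use two classical facts about $\partial_tg=\dv(A\nabla g)$ in $P_1$, with $A$ bounded, measurable and uniformly elliptic \cite{LSU,Mos}. First, solutions satisfy $\osc_{P_r}g\le cr^{\alpha}\|g\|_\infty$ for some $\alpha>0$. Second, for each $\nu>0$ there is $\delta\in(0,\frac12)$ such that every nonnegative supersolution with $|\{g\ge\frac12\}|\ge\nu$ satisfies $g\ge\delta$ in $P_\delta$.

\begin{lemma}\label{lem.par}
There is $\alpha_1\in(0,1)$ such that every solution that is independent of $x$ and satisfies $|\nabla w|\le1$ has an expansion of order $\alpha_1$. The exponent and the constant depend only on $n,p,L$.
\end{lemma}

\begin{proof}
It suffices to prove
\begin{equation}\label{gradosc}
\osc_{P_r}\nabla w\le cr^{\alpha'}\qquad\text{for some }\alpha'=\alpha'(n,p,L)>0.
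\end{equation}
Indeed, with $q=\nabla w(0)$ we have $\T(w-q\cdot v)=\dv(b(t,\nabla w)-b(t,q))$. Then \eqref{Bprop} and Lemma \ref{lem.poinc}(a) on $Q_r$ give the expansion with $\alpha_1=\alpha'\min\{1,p-1\}$.

Since $s_b>0$, difference quotients show that $g=\partial_ew$ solves $\partial_tg=\dv(A\nabla g)$ for each unit vector $e$, where $A=\nabla_\xi b(t,\nabla w)$. If $|q_b|\ge2$, then $\varpi(\nabla w)\approx1$ and \eqref{gradosc} follows. Otherwise we add $q_b\cdot v$ to $w$ and use Lemma \ref{lem.scale} with $\lambda=3$. After enlarging $L$, this reduces matters to $q_b=0$. Then $\varpi\approx1$ for $\frac14\le|\xi|\le1$. On the whole unit ball, $\varpi\le1$ if $p\ge2$ and $\varpi\ge1$ if $p<2$.

\emph{Step 1: there is $\nu>0$ such that $|\{g<\frac12\}|\le\nu$ implies $g\ge\frac14$ in $P_{1/2}$.} Let $\frac14\le k'<k\le\frac12$, let $\zeta$ be a cutoff with $\|\zeta\|_{C^2}\le M$, where $M\ge1$, and let $S=\{g<k,\ \zeta>0\}$. Testing with $(k-g)_+\zeta^2$ produces the error term
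\[
\int(k-g)_+A\nabla g\cdot\nabla\zeta^2.
\]
If $p\ge2$, we treat it by Young's inequality and $\varpi\le1$. If $p<2$, we write $A\nabla g=\partial_e[b(t,\nabla w)]$ and integrate by parts. The term is then at most $c\int_S(M^2+M\zeta|\nabla g|)$, and we use Young's inequality and $\varpi\ge1$. In both cases
\[
\sup_t\int(k-g)_+^2\zeta^2+\int_S\varpi(\nabla w)|\nabla g|^2\zeta^2\le cM^2|S|.
\]
The gradient of $y=\min\{(k-g)_+,k-k'\}$ vanishes outside $\{g\ge\frac14\}$, where $\varpi\approx1$. The parabolic Sobolev inequality for $y\zeta$ therefore gives
\[
(k-k')^{2+4/n}\,|\{g<k',\ \zeta=1\}|\le c(M^2|S|)^{1+2/n}.
\]
Let $Y_j$ be the measure of $\{g<\frac14+2^{-j-2}\}\cap P_{1/2+2^{-j-1}}$. Then $Y_{j+1}\le c^{j+1}Y_j^{1+2/n}$, so $Y_j\to0$ if $Y_0\le\nu$ is small.

\emph{Step 2: an alternative.} Suppose $|\{g<\frac12\}|>\nu$. The function $\min\{1-g,\frac12\}$ is a nonnegative supersolution for the uniformly elliptic matrix that equals $A$ on $\{g>\frac12\}$ and the identity elsewhere. Hence $g\le1-\delta$ in $P_\delta$. Letting $e$ vary, we conclude that
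\[
\text{(i)}\ \ |\nabla w|\ge\tfrac14\ \text{ in }P_{1/2}\qquad\text{or}\qquad\text{(ii)}\ \ |\nabla w|\le1-\delta\ \text{ in }P_\delta.
\]

\emph{Step 3: iteration.} In case (ii), apply Lemma \ref{lem.scale} with $\lambda=1-\delta$ and a fixed small radius. The rescaled solution satisfies the same hypotheses, again with $q_b=0$. If (ii) occurs $j$ times in a row, then $|\nabla w|\le(1-\delta)^j$ on a cylinder containing $P_{\sigma^j}$, where $\sigma=\sigma(n,p,L)\in(0,1)$. If (i) occurs next, the rescaled equation for $g$ is uniformly parabolic in $P_{1/2}$. Thus $\osc_{P_{r\sigma^j}}\nabla w\le c(1-\delta)^jr^\alpha$ for $r\le1$. Together these bounds give \eqref{gradosc}.
\end{proof}

The next lemma replaces the gradient bound by a bound on the solution.

\begin{lemma}\label{lem.lip}
Let $\mathcal S$ be the class of all solutions, or of all solutions independent of $x$. Suppose that every $w\in\mathcal S$ with $|\nabla w|\le1$ has an expansion of order $\alpha$ with a uniform constant. Then every $w\in\mathcal S$ with $|w|\le K$ has one, with a constant that depends in addition only on $K$.
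\end{lemma}

\begin{proof}
Both classes are invariant under Lemma \ref{lem.scale}. Let $S=\esssup_{Q_1}d^2|\nabla w|<\infty$ and suppose $S\ge1$. Choose $z_0$ such that $w(t_0,x_0,\cdot)$ is differentiable at $v_0$ and $d_0^2|\nabla w(z_0)|\ge S/2$, where $d_0=d(z_0)$. Put
\[
\lambda=8|\nabla w(z_0)|\ge1,\qquad r=d_0\lambda^{-1/2}/8,\qquad\tau=r^2\lambda/\varphi(\lambda)\le d_0^2/64.
\]
By \eqref{incl}, $|\nabla w|\le\lambda$ in $Q_{r,\tau}(z_0)$. The rescaled solution satisfies $|\nabla\tilde w|\le1$, $|\nabla\tilde w(0)|=\frac18$ and $|\tilde w|\le K/(r\lambda)$. Its expansion forces $\sup|\tilde w|\ge1/c$. Hence $d_0\lambda^{1/2}\le cK$ and $S\le cK^2$.

Thus $|\nabla w|\le c(1+K^2)$ in $Q_{1/2}$. One more use of Lemma \ref{lem.scale}, at the origin and with this bound as $\lambda$, gives the expansion.
\end{proof}

We now come to the key estimate in the position variable.

\begin{lemma}[Galilean transfer of regularity]\label{lem.x}
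If $w$ is a solution with $|\nabla w|\le1$, then
\[
|w(t,x,v)-w(t,x',v)|\le c|x-x'|^{2/5}\qquad\text{in }Q_{1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{osc} we may assume $|w|\le c$ in $Q_{1/2}$. Fix $t_0\in(-\frac1{16},0]$ and $h\in\R^n$ with $\tau:=|h|\le\frac1{16}$. For $t\in[t_0-\tau,t_0]$ let
\[
w_h(t,x,v)=w(t,x+(t-t_0+\tau)h,v+h),\qquad u=w_h-w.
\]
The function $w_h$ solves the same equation as $w$. Hence $\T u=\dv F$, where $F=b(t,\nabla w_h)-b(t,\nabla w)$ satisfies $|F|\le c$ and $F\cdot\nabla u\ge0$.

Let $l=20n$, and let $\zeta(x,v)$ be a cutoff supported in $B_{1/16}\times B_{3/8}$ and equal to $1$ on $G=B_{1/32}\times B_{1/3}$. By \eqref{chain} and the boundedness of $u$, the function $y(t)=\int|u|^l\zeta^l\,dx\,dv$ satisfies
\[
y'\le c\int|u|^{l-1}\zeta^{l-1}\le cy^{1-1/l}.
\]
At time $t_0-\tau$ we have $|u|\le|h|$. Therefore $y(t_0)^{1/l}\le c(|h|+\tau)=2c|h|$. Using $|\nabla w|\le1$ once more, we get for the increment $k=\tau h$
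\[
\|w(t_0,\cdot+k,\cdot)-w(t_0,\cdot,\cdot)\|_{L^l(G)}\le c|h|=c|k|^{1/2}.
\]
Every $k$ with $|k|\le2^{-8}$ is of this form, and the same bound holds for increments in $v$. So on small balls $B_r\subset G\subset\R^{2n}$, the $L^l$ distance of $w(t_0)$ from its mean is at most $cr^{1/2}$. Campanato's criterion gives H\"older continuity with exponent $\frac12-\frac{2n}l=\frac25$.
\end{proof}

\begin{theorem}\label{thm.const}
There is $\alpha_0=\alpha_0(n,p,L)\in(0,1)$ such that every solution with $|w|\le K$ has an expansion of order $\alpha_0$, with constant $c(n,p,L,K)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem.lip} it suffices to treat solutions with $|\nabla w|\le1$. Let $r\le\frac18$. Choose a smooth $\phi(t,v)$ with $|\phi-w(t,0,v)|\le r^{6/5}$ on $\overline{P_r}$. Let $\bar w$ be the solution from Lemma \ref{lem.exist} in $(-r^2,0)\times\mathbb T\times B_r$, with field $b$ and data $\phi$. It has a bounded gradient, and by uniqueness it is independent of $x$.

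By Lemma \ref{lem.x}, $|w-\phi|\le cr^{6/5}$ for $|x|\le4r^3$. The comparison principle with weight $\chi_r$ gives
\[
|w-\bar w|\le cr^{6/5}\quad\text{in }Q_r.
\]
By \eqref{osc}, $\osc\bar w\le\osc\phi\le cr$. Lemmas \ref{lem.par} and \ref{lem.lip}, applied to $(\bar w(r^2t,rv)-\bar w(0))/r$, give an affine $\ell$ with $|\bar w-\ell|\le cr(\theta/r)^{1+\alpha_1}$ in $Q_\theta$ for $\theta\le r/2$. For small $\theta$ we take $r=\theta^{9/10}$ and obtain
\[
\|w-\ell\|_{L^\infty(Q_\theta)}\le c\big(\theta^{27/25}+\theta^{1+\alpha_1/10}\big).
\]
This proves the theorem with $\alpha_0=\alpha_1/20$.
\end{proof}

\section{Comparison estimates}\label{sec4}
We first prove two lemmas that turn integral bounds into pointwise ones.

\begin{lemma}\label{lem.dg}
Let $\T u=\dv F+\mu$ in $Q_1$, with $\nabla u\in L^p$, $F\in L^{p'}$, $|u|\le K$, $\|\mu\|_{L^m}\le K$ and
\[
F\cdot\nabla u\ge K^{-1}(|\nabla u|^{\bar p}+|F|^{\bar p})-K.
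\]
Then $\int_{Q_{7/8}}|F\cdot\nabla u|\le c$. Moreover, there is $\nu=\nu(n,p,m,K)>0$ such that $|\{u>0\}|\le\nu$ implies $u\le1$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Let $l=\bar p'$ and $|k|\le K+1$. Let $0\le\zeta\le1$ be a cutoff that vanishes near the bottom and the sides of $Q_1$, with $\|\zeta\|_{C^1}\le M$, $M\ge1$. Put $S=\{u>k,\ \zeta>0\}$. We integrate \eqref{chain} with $\Psi=(u-k)_+^2$ against $\zeta^l$ and absorb $|F|\zeta^{l-1}|\nabla\zeta|$ by Young's inequality. This gives
\begin{equation}\label{cacc}
\int_S\big(|F\cdot\nabla u|+|\nabla u|^{\bar p}+|F|^{\bar p}\big)\zeta^l\le cM^l|S|^{1-1/m}.
\end{equation}
The choice $k=-K-1$ proves the first claim.

Next, $y=(u-k)_+^2\zeta^l$ solves $(\T-\Delta_v)y=\dv H+g$, where
\begin{align*}
H&=2(u-k)_+\zeta^lF-\nabla y,\\
g&=-2\cdot1_S\,\zeta^lF\cdot\nabla u+(u-k)_+^2\T\zeta^l+2(u-k)_+(\zeta^l\mu-F\cdot\nabla\zeta^l).
\end{align*}
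By \eqref{cacc}, $\|H\|_1+\|g\|_1\le cM^l|S|^{1-1/m}$. Since $m>N$, we can choose $\sigma<\frac N{N-1}$ with $\sigma(1-\frac1m)>1$. Let $Y_j$ be the measure of $\{u>1-2^{-j}\}\cap Q_{1/2+2^{-j-1}}$. Then \eqref{gamma} gives $Y_{j+1}\le c^{j+1}Y_j^{\sigma(1-1/m)}$, so $Y_j\to0$ if $Y_0$ is small.
\end{proof}

The hypotheses of Lemma \ref{lem.dg} survive, with a new $K$, if we rescale by fixed factors, change the sign of $u$, or subtract a fixed affine function.

\begin{lemma}\label{lem.sup}
Let $i\in\{1,2\}$ and $\frac{4n}{2n+i}<p<2+\frac in$. Let $b$ have $(\varphi,K)$-growth, and let $w$ be a bounded weak solution of $\T w=\dv b(z,\nabla w)$ in $Q_1$ with $\||w|^i\|_{*,Q_1}\le K$. Then $|w|\le c(n,p,K)$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Let $S=\esssup_{Q_1}d^\sigma|w|$, where $\sigma=\sigma(n,p,i)$ is fixed below, and suppose $S\ge2$. Choose a Lebesgue point $z_0$ such that $M=|w(z_0)|$ and $d_0=d(z_0)$ satisfy $d_0^\sigma M\ge S/2$. Then $M\ge1$.

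For $r\le d_0/8$ let $\lambda=M/r\ge1$. The number $\tau=r^2\lambda/\varphi(\lambda)$ depends continuously on $r$ and lies between $r^2$ and $r^pM^{2-p}$. We choose $r$ as follows.
\begin{itemize}
\item If $p\ge2$, let $r=d_0/8$. Then $r^pM^{2-p}\le\tau\le r^2$.
\item If $p<2$, choose $r\le d_0/8$ with $\tau=(d_0/8)^2$. Then $r^p\ge\tau M^{p-2}$.
\end{itemize}
By \eqref{incl}, the function $\tilde w$ from Lemma \ref{lem.scale} satisfies $|\tilde w|\le2^{\sigma+1}$. It also has the Lebesgue value $\pm1$ at the origin, so it is not bounded by $\frac12$ in $Q_{1/2}$. By \eqref{coerc} and Lemma \ref{lem.dg}, applied to $\pm4\tilde w-1$, we get $|\{|\tilde w|>\frac14\}|\ge\nu$.

The slices of $Q_{r,\tau}(z_0)$ have measure $cr^{2n}\tau^n$. It follows that $M^ir^{2n}\tau^n\le c$, and hence
\[
M^{i-n(p-2)}d_0^{\,n(p+2)}\le c\quad\text{if }p\ge2,\qquad M^{i-2n(2-p)/p}d_0^{\,2n+4n/p}\le c\quad\text{if }p<2.
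\]
In the stated range the exponent of $M$ is positive. Taking for $\sigma$ the ratio of the exponents of $d_0$ and $M$, we obtain $S\le c$.
\end{proof}

Now let $b,b_0$ be admissible fields on $Q_1$, and let $u$ be a weak solution of
\begin{equation}\label{eq.u}
\T u=\dv b(z,\nabla u)+\mu\quad\text{in }Q_1,
\end{equation}
with $u,\nabla u,\mu$ in their respective spaces on all of $Q_1$. Extend $b_0$ to $x\in\mathbb T$ by $b_0(t,0,v,\xi)$ for $|x|\ge1$; if $b_0$ is only measurable in $x$, use $|\xi-\xi_*|^{p-2}(\xi-\xi_*)$ instead. Let $w^\eps$ be the solution from Lemma \ref{lem.exist} in $(-\frac14,0)\times\mathbb T\times B_{1/2}$ with field $b_0$. As data we take $u_\eps$, multiplied by a cutoff in $x$ that equals $1$ on $B_{1/2}$ and is supported in $B_{3/4}$. Put $U=w^\eps-u_\eps$.

\begin{lemma}\label{lem.comp}
As $\eps\to0$, the following holds.
\begin{enumerate}
\item[(a)] If $b_0=b$ and $\|\mu\|_1\le1$, then $\limsup\|U\|_{*,Q_{1/2}}\le c(n)\|\mu\|_1^{1/2}$. If $b_0=b$ and $\mu=0$, then $\|U^2\|_{*,Q_{1/2}}\to0$.
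\item[(b)] If $b$ is $\delta$-close to $b_0\in\B$ with $\delta\le\delta_0(n,p,L)$, and if $|u|\le K$ and $\|\mu\|_{L^m}\le\delta$, then $\limsup\|U\|_{L^2(Q_{1/2})}^2\le c\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\chi_{1/2}$. Near its support,
\[
\T U=\dv\big(b_0(z,\nabla w^\eps)-b(z,\nabla u_\eps)-e_\eps\big)-\mu_\eps,
\]
where $e_\eps=(b(\cdot,\nabla u))_\eps-b(\cdot,\nabla u_\eps)\to0$ in $L^{p'}$. Put
\[
J=(b_0(z,\nabla w^\eps)-b_0(z,\nabla u_\eps))\cdot\nabla U\ge0.
\]
By admissibility, $|\nabla U|^p\le C(J+1+|\nabla u_\eps|^p)$ with $C$ independent of $\eps$. So for every small $\eta>0$,
\[
|e_\eps||\nabla U|\le\tfrac12J+\eta(1+|\nabla u_\eps|^p)+C_\eta|e_\eps|^{p'}.
\]
If $\Psi(0)=\Psi'(0)=0$ and $0\le\Psi''\le1$, then \eqref{energy} yields, uniformly in $t$,
\begin{equation}\label{comp}
\int_{\{t\}}\Psi(U)\chi+\frac12\int_{-1/4}^t\!\int\chi\Psi''(U)J\le\int_{-1/4}^t\!\int\chi\Big(\Psi''(U)\,|(b-b_0)(z,\nabla u_\eps)|\,|\nabla U|+|\Psi'(U)\mu_\eps|\Big)+o(1).
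\end{equation}
For the first claim in (a), take $\Psi'(y)=\max\{-1,\min\{1,y\}\}$, so that $\Psi(y)\ge\frac12\min\{y^2,|y|\}$. For the second, take $\Psi=y^2/2$.

For (b) we also take $\Psi=y^2/2$. Let $\Phi(y)=y\varphi(y)$. By \eqref{Bprop}, $J\ge c^{-1}\Phi(|\nabla w^\eps|)$ where $|\nabla w^\eps|$ exceeds a large multiple of $|\nabla u_\eps|$. Hence $\Phi(|\nabla w^\eps|)\le c(J+\Phi(|\nabla u_\eps|))$ everywhere. Since $\varphi(y)y'\le\Phi(y)+\Phi(y')$, we get
\[
|(b-b_0)(z,\nabla u_\eps)|\,|\nabla U|\le c\delta\big(J+1+\Phi(|\nabla u_\eps|)\big).
\]
For small $\delta$ the term with $J$ is absorbed in \eqref{comp}. By Lemma \ref{lem.dg}, $\int\chi\Phi(|\nabla u_\eps|)\to\int\chi\Phi(|\nabla u|)\le c$. Finally $|U|\le2K$, so the term with $\mu_\eps$ is at most $c\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.bdd}(a)]
After a translation and a dilation we may assume $Q_1\Subset\Omega$. By \eqref{chain} with $\Psi=y^2$, we have $\|f^2\|_{*,Q_1}<\infty$. Apply Lemma \ref{lem.comp}(a) with $b_0=b=a$. The functions $w^\eps$ are bounded solutions, they converge to $f$ in $L^2(Q_{1/2})$, and $\|(w^\eps)^2\|_{*,Q_{1/2}}$ stays bounded. Lemma \ref{lem.sup} with $i=2$ bounds them uniformly in $Q_{1/4}$, and so it bounds $f$.
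\end{proof}

\section{Decay estimates and proofs of main results}\label{sec5}

\subsection{Excess decay}
We first work in normalized variables.

\begin{lemma}[Improvement of flatness]\label{lem.flat}
There is $C_0=C_0(n,p,L)\ge1$ such that for all $\theta\in(0,\frac1{32}]$ and $\eta>0$ there is $\delta>0$ with the following property. Let $u$ solve \eqref{eq.u}, where $b$ is admissible and $\delta$-close to some $b_0\in\B$.
\begin{enumerate}
\item[(a)] If $|u|\le1$ and $\|\mu\|_{L^m}\le\delta$, there is an affine $\ell$ with $|\nabla\ell|\le C_0$ and $|u-\ell|\le C_0\theta^{1+\alpha_0}$ in $Q_\theta$.
\item[(b)] If \eqref{range} holds, $\|u\|_{*,Q_1}\le1$ and $\|\mu\|_1\le\delta$, there is an affine $\ell$ with $|\nabla\ell|\le C_0$ and
$\|(|u-\ell|-C_0\theta^{1+\alpha_0})_+\|_{*,Q_\theta}\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We prove this for $|u|\le K$ and $\theta\le\frac18$, with $C_0$ depending on $K$. Take $w=w^\eps$ from Lemma \ref{lem.comp}(b), with $\eps$ so small that $\|u-w\|_{L^2(Q_{1/2})}^2\le c\delta$. By Lemma \ref{lem.exist}, $|w|\le K$ and $\nabla w$ is bounded. Theorem \ref{thm.const} gives an affine $\ell$ with bounded coefficients and
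\[
|w-\ell|\le H:=c\theta^{1+\alpha_0}\quad\text{in }Q_{2\theta}.
\]
Hence $|\{|u-\ell|>2H\}\cap Q_{2\theta}|\le c\delta H^{-2}$. Rescaled from $Q_{2\theta}$ to $Q_1$, the functions $\pm(u-\ell)/H-2$ satisfy the hypotheses of Lemma \ref{lem.dg}, with a constant that depends on $\theta$ but not on $\delta$. For small $\delta$ we obtain $|u-\ell|\le3H$ in $Q_\theta$.

(b) Now let $w^\eps$ be the comparison function with field $b$. By Lemma \ref{lem.comp}(a), $\|w^\eps\|_{*,Q_{1/2}}\le c$ for small $\eps$. Lemma \ref{lem.sup} with $i=1$ gives $|w^\eps|\le c$ in $Q_{1/4}$. Applying (a) to $w^\eps$ on $Q_{1/4}$, we find affine functions $\ell_\eps$ with bounded coefficients and $|w^\eps-\ell_\eps|\le C_0\theta^{1+\alpha_0}$ in $Q_\theta$. Therefore
\[
\|(|u_\eps-\ell_\eps|-C_0\theta^{1+\alpha_0})_+\|_{*,Q_\theta}\le c(\theta)\delta^{1/2}.
\]
Along a subsequence, $\ell_\eps$ converges and $u_\eps(t)\to u(t)$ in $L^1$ for almost every $t$. The claim follows for small $\delta$.
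\end{proof}

\begin{lemma}[Excess decay]\label{lem.decay}
There are $C_0\ge1$ and $\gamma,\rho,\delta\in(0,1)$, depending only on $n,p,\Lambda,m$, with $\rho^{-\gamma}\ge C_0+2$ and $\gamma p\le1-N/m$, such that the following holds. Let $a$ have moduli $(\omega,\omega_0)$ and let $f$ be a weak solution of \eqref{eq.main}. Let $\ell$ be affine with gradient $q$, let $r,\lambda>0$, and put
\[
\kappa=s+|q|+\lambda,\qquad Q=Q_r^\kappa(z_0)\Subset\Omega,\qquad\tilde r=r\max\{1,\kappa^{(2-p)/3}\}.
\]
Suppose that
\begin{equation}\label{small}
\omega(\tilde r)\frac\kappa\lambda+\omega_0(\tilde r)\le\delta\qquad\text{and}\qquad\|f-\ell\|_Q\le r\lambda
\end{equation}
in one of the following two settings:
\begin{enumerate}
\item[(a)] $\|\cdot\|_Q=\|\cdot\|_{L^\infty(Q)}$ and $r^{1-N/m}\kappa^{(2-p)(1-\frac{n+1}m)}\|\mu\|_{L^m(Q)}\le\delta\lambda$;
\item[(b)] $\|\cdot\|_Q=\|\cdot\|_{*,Q}$, \eqref{range} holds, and $\kappa^{n(p-2)}r^{-4n-1}|\mu|(Q)\le\delta\lambda$.
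\end{enumerate}
Then there is an affine $\ell'$, whose gradient $q'$ satisfies $|q'-q|\le C_0\lambda$, such that for every $\lambda'\in[\rho^\gamma\lambda,\rho^{-\gamma}\lambda]$ and $\kappa'=s+|q'|+\lambda'$,
\[
Q':=Q^{\kappa'}_{\rho r}(z_0)\subset Q\qquad\text{and}\qquad\|f-\ell'\|_{Q'}\le\rho r\lambda'.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: normalization.} Let $\tau=\kappa^{2-p}r^2$ and $\bar z=(\bar t,\bar x,\bar v)=z_0\circ(\tau t,r\tau x,rv)$. The function $u(z)=(f-\ell)(\bar z)/(r\lambda)$ solves \eqref{eq.u} with right-hand side $\tau\mu(\bar z)/(r\lambda)$ and field
\[
b(z,\xi)=\frac{a(\bar z,q+\lambda\xi)-a(\bar t,\bar x,v_0,q)}{\lambda\kappa^{p-2}}.
\]
The subtracted term does not depend on $v$, so it has no divergence. The field $b$ is admissible, with $\xi_*=-q/\lambda$. The right-hand side has norm at most $\delta$, in $L^m$ in case (a) and in $L^1$ in case (b).

Let $\bar b(t,\xi)=b(t,0,0,\xi)$ and $\bar\varphi(y)=\big((s+|q|+\lambda y)/\kappa\big)^{p-2}y$. Use \eqref{mod.v} at $q+\lambda\xi$ and \eqref{mod.x} at the pair $q+\lambda\xi$, $q$. Since $(s+|q|+\lambda y)^{p-1}\le\kappa^{p-1}(1+\bar\varphi(y))$, this gives
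\[
|b(z,\xi)-\bar b(t,\xi)|\le c\Big(\omega(\tilde r)\frac\kappa\lambda+\omega_0(\tilde r)\Big)(1+\bar\varphi(|\xi|))\le c\delta(1+\bar\varphi(|\xi|)).
\]
By Assumption \ref{assump}, $\bar b(t,\cdot)\in W^{1,1}_{\rm loc}$. Its Jacobian is elliptic and bounded with the weight $\big((s+|q+\lambda\xi|)/\kappa\big)^{p-2}$. Mollify $\bar b$ in $\xi$ at a scale $\eps\le1$ and subtract the value at $\xi=0$. As $p-2>-1$, the average of $(s/\lambda+|\cdot|)^{p-2}$ at scale $\eps$ is comparable to $(s/\lambda+\eps+|\cdot|)^{p-2}$. So we obtain a field $b_0\in\B(L)$ with $L=L(n,p,\Lambda)$, $s_{b_0}=s/\lambda+\eps$ and $q_{b_0}=q/\lambda$. Moreover $|b_0-\bar b|\le o(1)(1+|\xi|^{p-1})$ as $\eps\to0$, uniformly in $t$. For small $\eps$, the field $b$ is thus $c\delta$-close to $b_0$.

\emph{Step 2: the constants.} Take $\alpha_0$ and $C_0$ from Theorem \ref{thm.const} and Lemma \ref{lem.flat}. Choose $\gamma>0$ with
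\[
\gamma p\le1-N/m,\qquad(1-\gamma|p-2|)(1+\alpha_0)\ge1+3\gamma.
\]
Then choose $\rho$ with $\rho^{-\gamma}\ge C_0+2$ and $\theta:=\rho^{1-\gamma|p-2|}\le\frac1{32}$. Thus $C_0\theta^{1+\alpha_0}\le\frac12\rho^{1+\gamma}$. Let $\tilde\ell$ be the affine function from Lemma \ref{lem.flat}, and define $\ell'$ by $(\ell'-\ell)(\bar v)=r\lambda\tilde\ell(v)$. Then $|q'-q|\le C_0\lambda$, and hence $\rho^{2\gamma}\le\kappa'/\kappa\le\rho^{-2\gamma}$.

In the variable $z$, the cylinder $Q'$ becomes $Q_{\rho,\tau'}$ with $\tau'=\rho^2(\kappa'/\kappa)^{2-p}$. It is contained in $Q_\theta$, and its slices have measure at least $1/c(\rho)$. If $\eta$ and then $\delta$ are small, we obtain $\|u-\tilde\ell\|_{Q_{\rho,\tau'}}\le\rho^{1+\gamma}$ in both settings. Scaling back gives the claim, since $\rho^\gamma\lambda\le\lambda'$.
\end{proof}

In the next two proofs, $\kappa_k$, $\tilde r_k$ and $Q^{(k)}$ are the quantities $\kappa$, $\tilde r$ and $Q$ of Lemma \ref{lem.decay} that belong to $\ell_k$, $r_k$ and $\lambda_k$. We write $q_k=\nabla\ell_k$.

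\subsection{H\"older continuity of the gradient}

\begin{proof}[Proof of Theorem \ref{thm.hol}]
Let $\alpha=\gamma/3$ and $\beta<\alpha$. Let $z_0$ range over a compact set, and let $M\ge1+s$ bound $|f|$ and $\|\mu\|_{L^m}$ near this set. For a small $r_0\le1$ put $\ell_0=0$, $\lambda_0=M/r_0$ and $r_k=\rho^kr_0$. As $r_0\to0$, the cylinder $Q^{(0)}$ shrinks to $z_0$ and $\tilde r_0\to0$. Also $\|f\|_{L^\infty(Q^{(0)})}\le r_0\lambda_0$.

We iterate Lemma \ref{lem.decay}(a). Let $H=2C_0/(1-\rho^\beta)$, and let $j\in[1,\infty]$ be the first index with $s+|q_j|>H\lambda_j$. We choose
\[
\lambda_{k+1}=\rho^\gamma\lambda_k\quad\text{for }k<j,\qquad\lambda_{k+1}=\rho^\beta\lambda_k\quad\text{for }k\ge j.
\]
Suppose the iteration has reached step $k$, and let $i=\min\{k,j\}$. If $k\ge j$, then $|q_k-q_j|\le H\lambda_j/2$ and $s+|q_j|\le(H+C_0)\rho^{-\gamma}\lambda_j$. So in all cases, with $c$ independent of $r_0$,
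\[
\lambda_i\le\kappa_k\le c\lambda_i,\qquad\lambda_k=\rho^{\gamma i+\beta(k-i)}\lambda_0.
\]
Since the cylinders are nested, $\tilde r_k\le\tilde r_0$ and $\tilde r_k\le c\rho^{k-i}\tilde r_i\le c\rho^{k-i}\tilde r_0$. Therefore
\[
\omega(\tilde r_k)\frac{\kappa_k}{\lambda_k}+\omega_0(\tilde r_k)\le c\tilde r_0^{\,\beta}+\omega_0(\tilde r_0).
\]
Next let $e=1+(p-2)(1-\frac{n+1}m)\in(0,p]$. Both $\gamma e$ and $\beta$ are at most $1-N/m$, and $\lambda_0\ge1$. Hence
\[
r_k^{1-N/m}\frac{\kappa_k^{1-e}}{\lambda_k}\le cr_0^{1-N/m}\rho^{k(1-N/m)-\gamma ei-\beta(k-i)}\le cr_0^{1-N/m}.
\]
For small $r_0$, the hypotheses of Lemma \ref{lem.decay}(a) thus hold at every step, and $|f-\ell_k|\le r_k\lambda_k$ in $Q^{(k)}$ for all $k$.

We have $\kappa_k^{2-p}\ge(c\lambda_0)^{2-p}$ if $p\ge2$, and $\kappa_k^{2-p}\ge\rho^{\gamma i}$ if $p<2$. So $Q^{(k)}$ contains $Q_{R_k}(z_0)$ with $R_k=c_1\rho^{k+\gamma i/2}$, where $c_1>0$ is independent of $k$ and $z_0$. Because $\beta\le\gamma/3$, we have $\gamma-\beta\ge(1+\beta)\gamma/2$, and therefore
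\[
r_k\lambda_k=M\rho^{k+\gamma i+\beta(k-i)}\le cR_k^{1+\beta}.
\]
As $R_{k+1}\ge\rho^2R_k$, this proves \eqref{camp}.

By summation over dyadic radii, there is a single affine $\ell_{z_0}$ with bounded coefficients that works in \eqref{camp} for all $R$. Testing against bump functions shows that $\nabla\ell_{z_0}=\nabla f(z_0)$ almost everywhere. If $z_1\in Q_R(z_0)$, then $Q_R(z_1)\subset Q_{2R}(z_0)$. Comparing $\ell_{z_0}$ and $\ell_{z_1}$ on $Q_R(z_1)$ gives $|\nabla\ell_{z_0}-\nabla\ell_{z_1}|\le cR^\beta$.
\end{proof}

\subsection{Potential estimates}

\begin{proof}[Proof of Theorem \ref{thm.pot}]
Let $z_0$ be a Lebesgue point of $\nabla f$ with respect to the cylinders $Q_r(z_0)$. Almost every point has this property \cite[Theorem 10.3]{IS20}. Fix $\psi\in C_c^\infty(Q_1)$ with $\int\psi=1$, and put
\[
C_1=3+4C_0+|Q_1|\,\|\nabla\psi\|_\infty,\qquad C_2=C_1^{|p-2|/2},\qquad\eta=\lambda/C_1.
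\]
For $\kappa\in[\eta,\lambda]$ we have $Q_r^\kappa\subset Q^\lambda_{C_2r}$. Let $r_k=\sigma\rho^kR$ with $\sigma\le1/(2C_2)$, and define
\[
e_k=\frac1\delta\Big(2\lambda\,\omega(C_2\sigma\rho^k)+C_1^{n|p-2|}\lambda^{n(p-2)}\frac{|\mu|(Q^\lambda_{C_2r_k}(z_0))}{r_k^{4n+1}}\Big),\qquad\eps_k=\sum_{j\ge0}\rho^{\gamma|k-j|}e_j.
\]
Then $e_k\le\eps_k$, $\eps_{k+1}\le\rho^{-\gamma}\eps_k$ and
\[
\sum_k\eps_k\le3\sum_ke_k\le c\lambda\int_0^{2C_2\sigma}\omega(r)\frac{dr}r+c\lambda^{n(p-2)}\int_0^R\frac{|\mu|(Q_r^\lambda(z_0))}{r^{4n+1}}\frac{dr}r.
\]
First choose $\sigma$ so that the first term on the right is at most $\eta/2$ and $\omega_0(C_2\sigma)\le\delta/2$. Then choose the constant in \eqref{pot} so large that
\[
\sum_k\eps_k\le\eta,\qquad s\le\eta,\qquad\|f-\ell_0\|_{*,Q^{s+\eta}_{r_0}(z_0)}\le r_0\eta
\]
for a suitable constant function $\ell_0$.

We iterate Lemma \ref{lem.decay}(b) with $\lambda_0=\eta$ and
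\[
\lambda_{k+1}=\max\{\rho^\gamma\lambda_k,\ \eps_{k+1},\ \eta-|q_{k+1}|\}.
\]
We claim that at each step
\begin{equation}\label{ind}
\max\{\eps_k,\eta-|q_k|\}\le\lambda_k\le\eta,\qquad|q_k|\le(1+4C_0)\eta,\qquad\|f-\ell_k\|_{*,Q^{(k)}}\le r_k\lambda_k.
\end{equation}
This is true for $k=0$. Assume it up to step $k$. Then $\eta\le\kappa_k\le\lambda$ and $\tilde r_k\le C_2\sigma\rho^k$. Since $\lambda_k\ge e_k$, the hypotheses of Lemma \ref{lem.decay}(b) hold, and we obtain $\ell_{k+1}$. The choice of $\lambda_{k+1}$ is allowed, because
\[
\eps_{k+1}\le\rho^{-\gamma}\lambda_k\qquad\text{and}\qquad\eta-|q_{k+1}|\le(1+C_0)\lambda_k\le\rho^{-\gamma}\lambda_k.
\]
This gives the first and the last assertion in \eqref{ind} for $k+1$.

For the middle one, let $j\le k$ be the last index with $|q_j|\le\eta$. For $j<i\le k$ we have $\lambda_i\le\frac12\lambda_{i-1}+\eps_i$. Hence $\sum_{i=j}^k\lambda_i\le2(\lambda_j+\sum_i\eps_i)\le4\eta$, and $|q_{k+1}|\le\eta+4C_0\eta$. This proves \eqref{ind}.

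Let $\psi_k$ be $\psi$ transplanted to $Q^{(k)}$, with unit mass. Integration by parts and \eqref{ind} give
\[
\Big|\int\psi_k\nabla f\,dz\Big|\le|q_k|+|Q_1|\,\|\nabla\psi\|_\infty\lambda_k\le C_1\eta=\lambda.
\]
Since $\kappa_k\in[\eta,\lambda]$, each $Q^{(k)}$ lies in a standard cylinder of comparable measure centred at $z_0$. So the left-hand side tends to $|\nabla f(z_0)|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.pot}]
Let $X=E(f;Q_R(z_0))/R+I_1^{|\mu|}(z_0,R)$ and $\lambda\ge1$. Put $\theta=1$ if $p\ge2$ and $\theta=\lambda^{(p-2)/2}$ if $p<2$. Then $Q^\lambda_{\theta r}\subset Q_r$ for all $r$. The slices of $Q_r$ have $\lambda^{n|p-2|}$ times the measure of those of $Q^\lambda_{\theta r}$. So for the radius $\theta R$, the bracket in \eqref{pot} is at most $s+\lambda^{1-\vartheta}X$. Now apply Theorem \ref{thm.pot} with $\lambda=(c(1+s+X))^{1/\vartheta}$.
\end{proof}

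\section{Counterexamples}\label{sec6}
Let $\mathcal D=(-1,1)\times\mathbb T\times B_1$, write $|x|$ for the distance to $0$ in $\mathbb T$, and let $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$. For $\eps\in(0,1)$ we construct a Lipschitz subsolution $\phi^-_\eps$ and a Lipschitz supersolution $\phi_\eps^+$ of \eqref{eq.model}. Below, $A$ is a large constant independent of $\eps$.

\emph{The case $p>2$.} Let $\sigma=\frac1{p-2}$, $\varrho=|t|+|x|$ and $g=(\eps+\varrho)^{-\sigma}$. Then $|\T g|\le cg^{p-1}$. Put
\[
\phi^-_\eps=Ag\,e^{v_1},\qquad\phi^+_\eps=Ag\,(6-e^{v_1}).
\]
We have $|\T\phi_\eps^\pm|\le cAg^{p-1}$ and $\mp\Delta_p\phi_\eps^\pm\ge c^{-1}(Ag)^{p-1}$. Since $p>2$, this suffices for large $A$.

\emph{The case $p<2$.} Let $\sigma=\frac p{2-p}$, $\varrho=|x|+|v|$ and $g=(\eps^{p'}+|x|^{p'}+|v|^{p'})^{-\sigma/p'}$. A computation gives $|\nabla g|^{p-2}\nabla g=-\sigma^{p-1}g\,v$, so $|\Delta_pg|+|\T g|\le cg$. Put
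\[
\phi^-_\eps=e^{A(1-t)}g,\qquad\phi^+_\eps=e^{A(3+t)}g.
\]
The prefactors are at least $1$ and $p<2$, so $|\Delta_p\phi_\eps^\pm|\le c\phi_\eps^\pm$. Also $\pm\T\phi_\eps^\pm\ge(A-c)\phi_\eps^\pm$. Again this suffices for large $A$.

In both cases $\phi_\eps^-$ increases as $\eps$ decreases, and
\begin{equation}\label{barriers}
c^{-1}(\eps+\varrho)^{-\sigma}\le\phi^-_\eps\le\phi^+_\eps\le c(\eps+\varrho)^{-\sigma}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.bdd}(b)]
Let $f^\eps$ solve \eqref{eq.model} in $\mathcal D$ with data $\phi_\eps^-$. By comparison, $\phi_\eps^-\le f^\eps\le\phi_\eps^+$, and $f^\eps$ increases as $\eps\downarrow0$. The limit $f$ is comparable to $\varrho^{-\sigma}$. This function belongs to $L^{\max\{2,p\}}(\mathcal D)$ if $\sigma p<n+1$ for $p>2$, and if $\sigma<n$ for $p<2$. These are exactly the assumptions on $p$. So $f^\eps\to f$ in $L^{\max\{2,p\}}$.

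By \eqref{chain} with $\Psi=y^2$, the gradients $\nabla f^\eps$ are locally bounded in $L^p$. The same identity for $u=f^\eps-f^{\eps'}$ gives, for every cutoff $\zeta\ge0$,
\[
\int\zeta\big(|\nabla f^\eps|^{p-2}\nabla f^\eps-|\nabla f^{\eps'}|^{p-2}\nabla f^{\eps'}\big)\cdot\nabla u\le C\big(\|u\|_2^2+\|u\|_p\big)\to0.
\]
Hence $\nabla f^\eps$ converges in $L^p_{\rm loc}$, and $f$ is a weak solution. It is unbounded in every $Q_r$. By Lemma \ref{lem.poinc}(a), so is $\nabla f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
Let $k_\eps=\phi_\eps^-(0)/2\approx\eps^{-\sigma}$, and let $f^\eps$ solve \eqref{eq.model} in $\mathcal D$ with data $(\phi_\eps^--k_\eps)_+$. By \eqref{barriers}, the data are supported in $\{\varrho\le c\eps\}$. By comparison,
\[
(\phi_\eps^--k_\eps)_+\le f^\eps\le c\eps^{-\sigma}.
\]

Let $p\ge2+\frac1n$, that is, $\sigma\le n$. Comparison with $0$ gives $f^\eps=0$ for $t\le-c\eps$. Starting from that time, we compare with $0$ again, using the weights $\chi=(\eps-t-|x-y|)_+$ with $|y|>(2c+2)\eps$. This shows that for $t\le0$ the support of $f^\eps$ lies in $\{|x|\le(2c+2)\eps\}$. Hence $\|f^\eps\|_{*,Q_1}\le c\eps^{n-\sigma}\le c$.

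Let $p\le2-\frac2{2n+1}$, that is, $\sigma\le2n$. For small $\eps$ the data vanish on $\{|v|=1\}$. Testing with convex approximations of $|\cdot|$ shows that $\|f^\eps(t)\|_{L^1}$ does not increase. Hence $\|f^\eps\|_{*,Q_1}\le c\eps^{2n-\sigma}\le c$.

In both cases $\esssup_{Q_{1/4}}f^\eps\ge k_\eps\to\infty$, so $\osc_{Q_{1/4}}f^\eps\to\infty$. By Lemma \ref{lem.poinc}(a), $\|\nabla f^\eps\|_{L^\infty(Q_{1/2})}\to\infty$.
\end{proof}

\appendix
\section{The boundary value problem}\label{appen}

\begin{proof}[Proof of Lemma \ref{lem.exist}]
\emph{Existence.} The operator $v\cdot\nabla_x$ is skew-symmetric on $\mathbb T$. So for $\eps>0$, the Galerkin method for monotone operators \cite[Chapter 2, Section 1]{Lio} gives a solution $U^\eps$ of
\[
\T U^\eps-\eps\Delta_xU^\eps-\dv b(z,\nabla\phi+\nabla U^\eps)=-\T\phi,\qquad U^\eps=0\ \text{ on }\partial_*\mathcal D.
\]
The energy identity bounds $U^\eps$ in $L^\infty_tL^2_{x,v}$, $\nabla U^\eps$ in $L^p$ and $\sqrt\eps\,\nabla_xU^\eps$ in $L^2$. Along a subsequence, $U^\eps\rightharpoonup U$, $U^\eps(t_2)\rightharpoonup U(t_2)$ and $b(z,\nabla\phi+\nabla U^\eps)\rightharpoonup F$. The limit satisfies $\T U=\dv F-\T\phi$ and $U=0$ on $\partial_*\mathcal D$. Mollification in $x$ shows that $U\in C([t_1,t_2];L^2)$ and that $U$ satisfies the energy identity. Therefore
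\[
\limsup_{\eps\to0}\int b(z,\nabla\phi+\nabla U^\eps)\cdot\nabla U^\eps\le-\frac12\|U(t_2)\|_2^2-\int U\,\T\phi=\int F\cdot\nabla U.
\]
Minty's argument gives $F=b(z,\nabla\phi+\nabla U)$, so $w=\phi+U$ is a solution. Uniqueness follows from the comparison principle. So do the bounds, since every function $k+\xi_*\cdot v$ is a solution.

\emph{The gradient bound.} Let $b\in\B$ and let $\phi$ be smooth. Constants $C$ may now depend on $b$ and $\phi$. Let $\psi=\phi+M(r^2-|v|^2)$ with $M$ large. Since $s_b>0$ and $|\nabla\psi|\le CM$, we have $\varpi(\nabla\psi)\ge C^{-1}\min\{1,M^{p-2}\}$. Thus
\[
-\dv b(t,\nabla\psi)\ge\varpi(\nabla\psi)(2M/L-C)\to\infty\qquad\text{as }M\to\infty,
\]
while $\T\psi=\T\phi$. So $\psi$ is a supersolution for large $M$. Together with the analogous subsolution, it gives $|w-\phi|\le M(r^2-|v|^2)$.

For $y,h\in\R^n$, the function $w(t,x+y+th,v+h)$ solves the same equation for $v\in B_r\cap(B_r-h)$. By the last bound, it differs from $w$ by at most $C(|y|+|h|)$ at the initial time and near the lateral boundary of this domain. By comparison, the same holds inside. Hence $w$ is Lipschitz in $(x,v)$.
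\end{proof}

\end{document}
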